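\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bB}{\mathbf B}
\newcommand{\mass}{\mathbf M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[A Euclidean minimizing surface of infinite genus]{A Euclidean minimizing surface of infinite genus with smooth boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short construction of a smooth simple closed curve in Euclidean $\R^4$ whose unique area minimizing surface has infinite genus. The surface is an embedded holomorphic curve. This proves a theorem of De Lellis, De Philippis and Hirsch with no perturbation of the metric, and answers a question left open in their paper.
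\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\R^n$ be a smooth oriented simple closed curve. In the parametric theory of Plateau's problem one prescribes a genus and minimizes among maps defined on a surface of that genus \cite{Douglas}. In the theory of Federer and Fleming \cite{FF} one minimizes the mass among all integral currents with boundary $\cur{\Gamma}$, and the topology is left free. To compare the two theories one needs to know whether a mass minimizer has finite genus.

For $n=3$ it does, because by the boundary regularity theorem of Hardt and Simon \cite{HS} the minimizer is a compact smooth surface with boundary. Some regularity of $\Gamma$ is necessary, as Fleming \cite{Fleming} showed with a rectifiable curve. For $n\geq 4$ the interior singularities are isolated branch points and self-intersections (Chang \cite{Chang}, with the proof completed by De Lellis, Spadaro and Spolaor, see \cite{DSS} and its companion papers). Infinite topology can therefore only accumulate at $\Gamma$. White \cite{White} conjectured that it does not when $\Gamma$ is real analytic.

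For smooth curves, De Lellis, De Philippis, Hirsch and Massaccesi \cite{DDHM} found a minimizing holomorphic disk in $\C^2$ with infinitely many double points. De Lellis, De Philippis and Hirsch \cite{DDH} then replaced the double points by necks. Their main result, \cite[Theorem 1.1]{DDH}, states that for all $\varepsilon>0$ and $N\in\mathbb N$ there is a smooth metric $g$ on $\R^4$, equal to the Euclidean metric $\delta$ outside the unit ball $\bB_1$ and with $\|g-\delta\|_{C^N}<\varepsilon$, for which a smooth curve in $\bB_1$ through the origin bounds a unique minimizer, and this minimizer is a smooth surface in $\bB_1\setminus\{0\}$ of infinite topology. Their method requires a change of metric, and they leave open whether there is a Euclidean example. We are not aware of a later answer. We prove that their theorem holds with $g=\delta$, which serves for all $\varepsilon$ and $N$ at once.

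\begin{theorem}\label{t:main}
There are a smooth oriented simple closed curve $\Gamma\subset\bB_1\subset\R^4$ passing through the origin and a smooth, embedded, connected, oriented surface $\Sigma\subset\bB_1\setminus\{0\}$ such that:
\begin{itemize}
\item[(a)] $\cur{\Sigma}$ is the unique area minimizing integral current in $(\R^4,\delta)$ with boundary $\cur{\Gamma}$;
\item[(b)] $\Sigma$ has infinite genus, and in particular infinite topology.
\end{itemize}
\end{theorem}

The origin is the only singular point. Changing one exponent in the construction gives the Euclidean version of the second example of \cite{DDH}, in which interior branch points accumulate at the boundary; see Theorem \ref{t:branching}.

\medskip

The idea is to start from a surface which already has all its handles. This is the double cover $w^2=h(z)$ of a disk $D$, where $h$ has infinitely many simple zeros converging to a point of $\partial D$ and vanishes there to infinite order. Its boundary consists of two smooth curves $w=\pm s(z)$, $z\in\partial D$, and the only defect is that they touch at that point. Split the Fourier series of $s$ to write $s=b-a$, with $a$ holomorphic inside $D$ and $b$ holomorphic outside. After the shear $w\mapsto w+a(z)$, one of the two curves becomes $w=b(z)$. The surface now continues across it as the graph of $b$, and so this curve is no longer part of the boundary.

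Thus there are no necks to insert, and the gluing of almost K\"ahler structures in \cite{DDH} is not needed. Uniqueness, which is deduced in \cite{DDH} from the boundary regularity theory of \cite{DDHM}, follows here from the area formula. No result of either paper is used.

\medskip

Several ingredients are borrowed. The function $h$ is one of the kind introduced in \cite[Section 2.3]{DDHM} and reused in \cite{DDH}. The splitting $s=b-a$ is the Sokhotski--Plemelj jump formula on a circle. Building the sheets of a complex curve from Cauchy integrals over the projection of its boundary is the method of Wermer \cite{Wermer} and of Harvey and Lawson \cite{HL}. The minimality of complex varieties is due to Federer \cite[5.4.19]{Fed}. Their uniqueness as minimizers is also classical. Lemma \ref{l:unique} below follows from the structure theorem of Harvey and Shiffman \cite{HSh} and Alexander \cite{Alexander}, and our direct proof uses power sums over fibers, a standard device in that subject.

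\section{Preliminaries}\label{s:prel}

We identify $\R^4$ with $\C^2$, with coordinates $(z,w)$ and K\"ahler form
\[
\omega=\tfrac i2\,dz\wedge d\bar z+\tfrac i2\,dw\wedge d\bar w .
\]
Complex curves carry their complex orientation. As in \cite{Fed}, integral currents have compact support. (Allowing unbounded supports changes nothing, since a minimizer of finite mass has bounded support by the monotonicity formula.) We will deduce Theorem \ref{t:main} from the following statement. It shows that the example is calibrated by a K\"ahler form, and so it also contains \cite[Theorem 2.2]{DDH}.

\begin{theorem}\label{t:main2}
There are a smooth oriented simple closed curve $\Gamma\subset\bB_1$ through the origin and a connected embedded complex curve $\Sigma\subset\bB_1\setminus\Gamma$ such that:
\begin{itemize}
\item[(a)] $\Sigma\cup\Gamma$ is compact and $(\Sigma\cup\Gamma)\setminus\{0\}$ is a smooth embedded surface with boundary $\Gamma\setminus\{0\}$;
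\item[(b)] $\Sigma$ has finite area and $\partial\cur{\Sigma}=\cur{\Gamma}$;
\item[(c)] $\Sigma$ has infinite genus in every neighborhood of the origin.
\end{itemize}
\end{theorem}

To pass from this to Theorem \ref{t:main} it suffices to apply the next lemma to $S=\cur{\Sigma}$.

\begin{lemma}\label{l:unique}
Let $S$ be an integral $2$-current in $\C^2$ whose oriented tangent planes are almost everywhere complex lines with the complex orientation. Then $S$ is the unique area minimizing integral current with boundary $\partial S$.
\end{lemma}

\begin{proof}
Wirtinger's inequality \cite[1.8.2]{Fed} states that $\langle\omega,\tau\rangle\leq 1$ for every unit simple $2$-vector $\tau$, with equality exactly for complex lines with the complex orientation. If $T$ is integral and $\partial T=\partial S$, then, since $\omega$ is exact,
\[
\mass(S)=S(\omega)=T(\omega)\leq\mass(T).
\]
So $S$ is minimizing. If $T$ is minimizing too, its tangent planes are complex almost everywhere. The cycle $R=T-S$ then has the form
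\[
R(\beta)=\int_E\theta\,\langle\beta,\tau\rangle\,d\cH^2 ,
\]
where $E$ is a bounded rectifiable set with complex tangent planes, $\tau$ is their complex orientation, and $\theta:E\to\Z\setminus\{0\}$ is integrable. We must show that $R=0$.

The Jacobians on $E$ of the two coordinate projections are $J_z=\langle\frac i2dz\wedge d\bar z,\tau\rangle$ and $J_w=\langle\frac i2dw\wedge d\bar w,\tau\rangle$, and $J_z+J_w=1$. Put $E_z=\{w:(z,w)\in E\}$. The area formula \cite[3.2.22]{Fed} gives, for integrable $u$,
\begin{equation}\label{e:area}
\int_E u\,J_z\,d\cH^2=\int_\C\sum_{w\in E_z}u(z,w)\,d\cH^2(z).
\end{equation}
Taking $u=|\theta|\geq1$ shows that $E_z$ is finite for almost every $z$, and that the functions
\[
p_k(z)=\sum_{w\in E_z}\theta(z,w)\,w^k,\qquad k=0,1,2,\dots
\]
are integrable. They have compact support. Since $dw\wedge dz$ vanishes on complex lines, for every $\psi\in C_c^\infty(\C)$ we get from \eqref{e:area}
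\[
0=R\big(d(\psi(z)\,w^k\,dz)\big)=R\big(\psi_{\bar z}\,w^k\,d\bar z\wedge dz\big)=2i\int_\C\psi_{\bar z}\,p_k\,d\cH^2 .
\]
By Weyl's lemma $p_k$ agrees almost everywhere with an entire function, which must be zero because its support is compact. Hence, for almost every $z$, the set $E_z$ is finite and $p_k(z)=0$ for all $k$. As the Vandermonde matrix of distinct points is invertible and $\theta\neq0$, this forces $E_z=\emptyset$. Now \eqref{e:area} gives $\int_E|\theta|J_z\,d\cH^2=0$. The same holds for $J_w$ by symmetry, and adding the two identities yields $\mass(R)=0$.
\end{proof}

\section{Proof of Theorem \ref{t:main2}: Part I}\label{s:part1}

In this section we construct a complex curve bounded by two disjoint smooth circles, one of which passes through the origin. Let $D=\{|z-1|<1\}$, so that $0\in\partial D$. Using the principal branches of $\Log z$ and $z^{-1/2}$, define
\[
h(z)=\exp(-z^{-1/2})\,\sin(\Log z),\qquad z\in\C\setminus(-\infty,0].
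\]
The zeros of $h$ are the points $e^{j\pi}$, $j\in\Z$, and they are simple. Those with $j\leq0$ lie in $D$ and the others lie outside $\overline D$. Since $|\sin(\Log z)|\leq\cosh\pi$, we have
\[
|h(z)|\leq\cosh\pi\cdot\exp\big(-\tfrac12|z|^{-1/2}\big)\qquad\text{for }|\arg z|\leq\tfrac{2\pi}3 .
\]
In particular $h$ becomes continuous on $\overline D$ if we set $h(0)=0$. For $z\in\overline D\setminus\{0\}$ the disk $U_z=\{\zeta:|\zeta-z|<|z|/2\}$ lies in the above sector. Hence, if $\sigma$ is a holomorphic square root of $h$ on $U_z$, Cauchy's estimates give
\begin{equation}\label{e:flat}
|\sigma^{(k)}(z)|\leq C_k\,|z|^{-k}\exp\big(-\tfrac15|z|^{-1/2}\big),\qquad k\geq0,
\end{equation}
with $C_k$ independent of $z$.

The domain $W=\C\setminus\big((-\infty,1]\cup[3,\infty)\big)$ is star-shaped about $2$, contains $\partial D\setminus\{0\}$, and contains no zero of $h$. Fix a holomorphic function $s$ on $W$ with $s^2=h$, and set $s(0)=0$.

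\begin{lemma}\label{l:split}
The restriction of $s$ to $\partial D$ is smooth. There are functions $a\in C^\infty(\overline D)$ and $b\in C^\infty(\C\setminus D)$, holomorphic in the interiors of their domains, such that $a(0)=b(0)=0$ and
\begin{equation}\label{e:jump}
a+s=b\qquad\text{on }\partial D .
\end{equation}
\end{lemma}

\begin{proof}
If $z\in\partial D$ and $0<|z|\leq1$, then $\re z=|z|^2/2\leq|z|/2$, so $|\im z|>|z|/2$ and $U_z\subset W$. By \eqref{e:flat}, $s$ and all its derivatives tend to $0$ as $z\to0$ along $\partial D$. Thus $s|_{\partial D}$ is smooth, and in the expansion $s(1+e^{it})=\sum_{n\in\Z}c_ne^{int}$ the coefficients decay faster than any power of $|n|$. For a constant $c$ put
\[
a(z)=c-\sum_{n\geq0}c_n(z-1)^n,\qquad b(z)=c+\sum_{n<0}c_n(z-1)^n .
\]
These series and all their termwise derivatives converge uniformly on $\overline D$ and on $\C\setminus D$ respectively, and \eqref{e:jump} holds. Since $s(0)=0$ we have $a(0)=b(0)$, and we choose $c$ to make this value zero.
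\end{proof}

Now define the compact set
\begin{equation}\label{e:X}
X=\big\{(z,w):z\in\overline D,\ (w-a(z))^2=h(z)\big\}\cup\big\{(z,b(z)):z\notin D,\ |z|\leq3\big\}
\end{equation}
and the curves
\[
\Gamma_1=\{(z,a(z)-s(z)):z\in\partial D\},\qquad\Gamma_2=\{(z,b(z)):|z|=3\}.
\]
These are graphs of smooth functions over disjoint circles, so they are disjoint smooth simple closed curves. The origin lies on $\Gamma_1$, and it is the only point of $X$ over $z=0$.

\begin{lemma}\label{l:surface}
$X\setminus\{0\}$ is a connected smooth embedded surface with boundary $(\Gamma_1\setminus\{0\})\cup\Gamma_2$, and its interior is a complex curve.
\end{lemma}

\begin{proof}
Over the complement of $\overline D$ the set $X$ is a holomorphic graph, smooth up to $\Gamma_2$. Over $D$ it is the zero set of $F=(w-a(z))^2-h(z)$. If $F=F_w=0$ at a point, then $w=a(z)$ and $h(z)=0$, so $F_z=-h'(z)\neq0$. Hence $X$ is a smooth complex curve over $D$.

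Next let $U\subset W\cap\{|z|<3\}$ be a small disk centered at a point of $\partial D\setminus\{0\}$. Over $U$ the set $X$ is the union of the graph of $a-s$ on $U\cap\overline D$ and the graph of
\[
v=\begin{cases}a+s&\text{on }U\cap\overline D,\\ b&\text{on }U\setminus D.\end{cases}
\]
By \eqref{e:jump} the function $v$ is well defined and continuous, so it is holomorphic on $U$ by Morera's theorem. The two graphs are closed in $U\times\C$, and they are disjoint because $s\neq0$ on $U$. The graph of $a-s$ is smooth up to its boundary, which is the part of $\Gamma_1$ over $U$.

Finally, the double cover of $D$ is connected, since a loop around a zero of $h$ exchanges its sheets. Its closure contains $\Gamma_1$ and meets the connected graph of $b$ over $\partial D\setminus\{0\}$. So $X\setminus\{0\}$ is connected.
\end{proof}

The boundary orientation of $\Gamma_1\setminus\{0\}$ projects to the counterclockwise orientation of $\partial D$, and thus it extends across the origin.

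\section{Proof of Theorem \ref{t:main2}: Part II}\label{s:part2}

It remains to join the two boundary curves and to verify (a), (b) and (c). A final dilation will then place the example in $\bB_1$.

\medskip
\noindent\emph{Step 1: A single boundary curve.}
By Lemma \ref{l:surface} there is a smooth embedded arc in $X\setminus\{0\}$ from $\Gamma_1\setminus\{0\}$ to $\Gamma_2$ which meets the boundary only at its endpoints, and does so transversally. Remove from $X$ a thin open band around this arc and round off the four corners. Call the resulting compact set $Y$. The two edges of the band join what is left of $\Gamma_1$ and $\Gamma_2$ into one smooth oriented simple closed curve $\Gamma$, and $Y\setminus\{0\}$ is a smooth surface with boundary $\Gamma\setminus\{0\}$. It is connected, because the remainder of $\Gamma_2$ joins the two sides of the cut. Set $\Sigma=Y\setminus\Gamma$. This proves (a).

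The part we removed has compact closure in $X\setminus\{0\}$. Hence there is $\rho\in(0,1)$ such that $Y=X$ and $\Gamma=\Gamma_1$ over $\{|z|<\rho\}$. From now on we let
\[
r_n=e^{-(n+1/2)\pi},
\]
with $n$ so large that $r_n<\rho$.

\medskip
\noindent\emph{Step 2: Area and boundary.}
If $z\in\overline D$ and $|z|=r_n$, the disk $U_z$ contains no zero of $h$, because $e^{\pi/2}>2$. So \eqref{e:flat} applies to both local branches of $\sqrt h$ at $z$. The set $\gamma_n=Y\cap\{|z|=r_n\}$ consists of the graphs of $a\pm\sqrt h$ and of $b$ over arcs of the circle $\{|z|=r_n\}$. The derivatives of these functions on those arcs are bounded independently of $n$, by \eqref{e:flat} and Lemma \ref{l:split}. Therefore $\gamma_n$ has length $O(r_n)$.

The circle $\{|z|=r_n\}$ avoids the zeros of $h$ and crosses $\partial D$ transversally. Thus $Y_n=Y\cap\{|z|\geq r_n\}$ is a compact surface with corners, bounded by $\gamma_n$ and $\Gamma\cap\{|z|\geq r_n\}$. By Stokes' theorem, for each smooth $1$-form $\alpha$ on $\C^2$,
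\begin{equation}\label{e:stokes}
\int_{Y_n}d\alpha=\int_{\Gamma\cap\{|z|\geq r_n\}}\alpha+O(r_n).
\end{equation}
When $d\alpha=\omega$ the left side is the area of $Y_n$, and the right side is bounded in $n$. The sets $Y_n$ increase to $Y\setminus\{0\}$, so $\Sigma$ has finite area. We may then let $n\to\infty$ in \eqref{e:stokes} for any $\alpha$, which gives $\partial\cur{\Sigma}=\cur{\Gamma}$. This proves (b).

\medskip
\noindent\emph{Step 3: Genus.}
For $m\geq1$ let $\Delta$ be the closed disk having the real segment $[r_{n+m},r_n]$ as a diameter. It lies in $D\cap\{|z|\leq r_n\}$ and contains exactly $m$ zeros of $h$, all in its interior. The part of $\Sigma$ over $\Delta$ is therefore a compact connected double cover of $\Delta$ with $m$ simple branch points. By the Riemann--Hurwitz formula its Euler characteristic is $2-m$. It has at most two boundary circles, so its genus is at least $(m-2)/2$. Here $m$ is arbitrary, and for large $n$ these subsurfaces lie in any prescribed neighborhood of the origin. This proves (c) and completes the proof of Theorems \ref{t:main2} and \ref{t:main}. \qed

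\section{Branching singularities}

The same construction gives the example of \cite[Section 6]{DDH} in the Euclidean metric.

\begin{theorem}\label{t:branching}
There is a smooth oriented simple closed curve $\Gamma\subset\bB_1$ through the origin which bounds a unique area minimizing integral current in $(\R^4,\delta)$, and this current has infinitely many interior branch points. They converge to the origin, which is the only boundary singular point.
\end{theorem}

\begin{proof}
Repeat Section \ref{s:part1} with $h^3$ and $s^3$ in place of $h$ and $s$. The estimate \eqref{e:flat} still holds, with other constants $C_k$, so Lemma \ref{l:split} is unchanged. The proof of Lemma \ref{l:surface} is affected only at the points $q_j=(z_j,a(z_j))$, where $z_j=e^{-j\pi}$ and $j\geq0$. Near $q_j$ the functions $\xi=h(z)$ and $\eta=w-a(z)$ are holomorphic coordinates on $\C^2$, in which $X$ is the cusp $\{\eta^2=\xi^3\}$. So $q_j$ is a branch point, and $q_j\to0$.

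The zeros of $h^3$ have odd order, so a loop around one of them still exchanges the sheets, and the regular part of $X$ is connected. In Step 1 of Section \ref{s:part2} we can thus choose the band away from the points $q_j$. In Step 2 each $Y_n$ contains finitely many cusps. Parametrizing them injectively by $t\mapsto(\xi,\eta)=(t^2,t^3)$ exhibits $Y_n$ as the one-to-one smooth image of a compact surface with corners, and Stokes' theorem on that surface gives \eqref{e:stokes}. Hence the regular part of $Y\setminus\Gamma$ defines an integral current with boundary $\cur{\Gamma}$. By Lemma \ref{l:unique} it is the unique minimizer, and a dilation places it in $\bB_1$.
\end{proof}

\end{document}
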